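\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bc{{\mathbf c}}\def\bh{{\mathbf h}}\def\bj{{\mathbf j}}
\def\bt{{\mathbf t}}\def\bx{{\mathbf x}}\def\by{{\mathbf y}}\def\bz{{\mathbf z}}
\def\bF{{\mathbf F}}\def\bG{{\mathbf G}}\def\ut{{\underline{\mathbf t}}}
\def\bbet{{\boldsymbol\beta}}
\def\C{\mathbb C}\def\N{\mathbb N}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\calB{{\mathcal B}}\def\calC{{\mathcal C}}\def\calT{{\mathcal T}}\def\calV{{\mathcal V}}
\def\frm{{\mathfrak m}}\def\frM{{\mathfrak M}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\dd{\,{\rm d}}

\title[Sums of boundedly many forms]{The Hasse principle for sums of boundedly many forms of large degree}
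\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $\eta>0$. We prove a version of Weyl's inequality, with an exponent independent of $k$, for every non-singular form of large degree $k$ in at least $(1+\eta)^k$ variables. Weyl differencing needs about $k2^k$ variables for such a bound. We deduce the Hardy--Littlewood asymptotic formula in $(1+\eta)^k$ variables for forms that split into a bounded number of blocks, where earlier methods require the number of blocks to grow like $k^2$. If the variables are confined to a hypersurface of degree $d$, then $O_\eta(d)$ blocks suffice. We also show that every non-singular form in $(1+\eta)^k$ variables is equidistributed modulo a prime $p$ on boxes of side $p^{O_\eta(1/k)}$.
\end{abstract}
\maketitle

\section{Introduction}

The circle method has two general ways of treating equations of large degree $k$. Weyl differencing applies to all forms, but consumes a factor $2$ for each unit of the degree. Vinogradov's method has only polynomial losses, but it extracts no more from a general form in many variables than from a polynomial in one variable. It therefore reaches only those equations which fall apart into very many independent pieces. The purpose of this paper is to develop an estimate that is free of the factor $2^k$ and needs only boundedly many pieces.

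We first fix some terminology. Given forms $F_1,\dots,F_R\in\Z[x_1,\dots,x_s]$ whose degrees have sum $K$, let $N_{\bF}(X)$ count their common zeros in $[-X,X]^s\cap\Z^s$. We say that the system \emph{satisfies the asymptotic formula} if
\begin{equation}\label{1.1}
N_{\bF}(X)=X^{s-K}\bigl(\calC+O(X^{-\nu})\bigr)
\end{equation}
for some $\nu>0$, where $\calC$ is the usual product of local densities. In all of our results $\calC$ is positive once there are non-singular zeros over $\R$ and over each $\Q_p$, so \eqref{1.1} implies the smooth Hasse principle. For forms of equal degree, let $\calV^*(\bF)\subseteq\C^s$ be the set on which the Jacobian matrix has rank less than $R$, and call
\[
B(\bF)=s-\dim\calV^*(\bF)
\]
the \emph{Birch rank}. A single form is non-singular when its Birch rank is $s$.

Birch \cite{Bir} proved \eqref{1.1} for one form $F$ of degree $k$ with $B(F)>(k-1)2^k$. After improvements by Browning and Prendiville \cite{BPr}, the condition was recently relaxed to $B(F)\ge 2^{k+1}-3$, for a smoothly weighted count, by Diao and Wurzinger \cite{DW}. Browning and Heath-Brown \cite{BHB} extended Birch's theorem to systems of differing degrees. Over function fields with a large constant field, Hase-Liu \cite{HL} has shown that quadratically many variables suffice, but his geometric argument has no known counterpart over $\Q$.

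Now suppose that $F$ is a sum of forms in pairwise disjoint sets of variables, which we call its \emph{blocks}. Such equations go back to Birch, Davenport and Lewis \cite{BDL}, and sums of binary forms were studied by Wooley \cite{W99}. Using Vinogradov's mean value theorem \cite{BDG,W19}, Brandes and Parsell \cite{BP} established \eqref{1.1} for such a form together with an arbitrary non-singular form $G$ of degree $d<k$. For blocks of equal size they need about
\begin{equation}\label{1.2}
2^{d+1}(d+2)k^2
\end{equation}
blocks. Refinements are due to Theorin Johansson \cite{TJ1,TJ2}. In these arguments a block is worth a single variable, however large it may be. Thus, even when $G$ is absent, neither method applies to a form with, say, $1.01^k$ variables and $o(k^2)$ blocks. We show that the number of blocks need not grow with $k$ at all.

\begin{theorem}\label{T1.1}
For each $\eta>0$ there is a number $u_0=u_0(\eta)$ for which the following holds. Let $k$ be large in terms of $\eta$, and let $F\in\Z[x_1,\dots,x_s]$ be a non-singular form of degree $k$ with $s\ge(1+\eta)^k$. If $F$ splits into blocks of at most $s/u_0$ variables each, then $F$ satisfies the asymptotic formula.
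\end{theorem}

Equations of lower degree can be imposed at a cost linear in their total degree.

\begin{theorem}\label{T1.2}
Let $\eta>0$, $d\ge2$ and $\rho\ge1$, and let $k$ be large in terms of these parameters. Let $F\in\Z[x_1,\dots,x_s]$ be a non-singular form of degree $k$ with $s\ge(1+\eta)^k$, which splits into blocks of at most $s/(\rho d\,u_0(\eta))$ variables each. Let $G_1,\dots,G_\rho\in\Z[x_1,\dots,x_s]$ be forms of degree $d$ with
\begin{equation}\label{1.3}
B(\bG)>2^d\rho(\rho+1)(d-1).
\end{equation}
Then the system $F=G_1=\dots=G_\rho=0$ satisfies the asymptotic formula.
\end{theorem}

In this range of $s$, the quantity \eqref{1.2} is therefore replaced by $u_0d$. Both the factor $k^2$ and the factor $2^d$ disappear.

These theorems rest on a new estimate for exponential sums, which makes no assumption on the shape of the form. For $0<\lambda\le1/10$ we put
\begin{equation}\label{1.4}
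\kappa=\frac{\lambda^2}{5\log(1/\lambda)}\qquad\text{and}\qquad\delta=\frac{\lambda\kappa}{5}.
\end{equation}
Note that $\lambda^{-4\lambda}$ tends to $1$ as $\lambda\to0$.

\begin{theorem}\label{T1.3}
Let $0<\lambda\le1/10$, let $k$ be large in terms of $\lambda$, and let $F\in\Z[x_1,\dots,x_s]$ be a form of degree $k$ with $B(F)\ge\lambda^{-4\lambda k}$. If $|\alpha-b/q|\le q^{-2}$ and $(b,q)=1$, then
\[
\sum_{|\bx|\le X}e\bigl(\alpha F(\bx)+g(\bx)\bigr)\ll X^{s+\eps}\Bigl(\frac1q+\frac q{X^k}\Bigr)^{\delta},
\]
uniformly for real polynomials $g$ of degree less than $k$.
\end{theorem}

Birch's estimate has the exponent $B(F)/((k-1)2^{k-1})$ in place of $\delta$. This is exponentially small in $k$ when $B(F)=c^k$ with $c<2$. When $q$ is near $X^{k/2}$, Theorem~\ref{T1.3} saves $X^{\delta k/2}$, while the multidimensional form of Vinogradov's method in \cite[Theorem~2.1]{BP} saves about $X^{1/k^2}$.

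The same method gives information on congruences, again for arbitrary forms.

\begin{theorem}\label{T1.4}
Let $F$ be as in Theorem~\ref{T1.3}. For every prime $p$, every integer $c$ and every $X$ with $p^{1/(\kappa k)}\le X\le p$, one has
\[
\#\{|\bx|\le X:F(\bx)\equiv c \ (\mathrm{mod}\ p)\}=\frac{(2\lfloor X\rfloor+1)^s}{p}\bigl(1+O(p^{-1/6})\bigr).
\]
\end{theorem}

Such a formula forces $X\gg p^{1/k}$, so the exponent is best possible apart from the constant $\kappa$. Completing the sums and applying Deligne's bound requires $X>p^{1/2}$.

Theorems \ref{T1.1} and \ref{T1.2} are special cases of a result in which the form need not split. The blocks may share any number of further variables, and they may be coupled by arbitrary terms of low degree.

\begin{theorem}\label{T1.5}
Let $0<\lambda\le1/10$ and let $k$ be large in terms of $\lambda$. Let $\rho\ge0$, $2\le d<k$ and $u$ be integers with
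\begin{equation}\label{1.5}
u\delta\ge2(\rho d+2)\qquad\text{and}\qquad\binom{uk+d}{d}\le2^{\lambda k}.
\end{equation}
Partition the variables as $\bx=(\bx_0,\bx_1,\dots,\bx_u)$, where $\bx_0$ may be empty, and suppose that
\[
F(\bx)=F_1(\bx_0,\bx_1)+\dots+F_u(\bx_0,\bx_u)+E(\bx).
\]
Here $F_1,\dots,F_u$ and $E$ are integral forms of degree $k$, and $E$ is zero or has degree at most $d$ in $(\bx_1,\dots,\bx_u)$. Assume that each form $F_i(\mathbf 0,\bx_i)$ has Birch rank at least $\lambda^{-4\lambda k}$. If $\rho\ge1$, let $G_1,\dots,G_\rho$ be integral forms of degree $d$ obeying \eqref{1.3}. Then the system $F=G_1=\dots=G_\rho=0$ satisfies the asymptotic formula.
\end{theorem}

We do not obtain the asymptotic formula for all non-singular forms in $(1+\eta)^k$ variables. That would follow from Theorem~\ref{T1.3} with an exponent $\delta>2$, whereas our $\delta$ is a small constant. The blocks serve only to make up this constant factor. The results are asymptotic in $k$, and we have not tried to optimise the constants.

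We now outline the proof of Theorem~\ref{T1.3}. Let $r$ be about $\lambda k$. We translate $\bx$ by the points $\bt$ of a box of side $H$ in a lattice of dimension $m$, where $m$ is slightly larger than $r$. The coefficient of a monomial of degree $j$ in $\bt$ is a polynomial of degree $k-j$ in $\bx$. One application of H\"older's inequality with a large exponent $2w$ removes all monomials of degree less than $k-2r$, at a price governed by their number. What remains has degree at most $2r$ in $\bx$, so Birch's method applies at a cost of $4^r$ instead of $2^k$. We use it unless the $2w$ translations solve a system of Vinogradov type of degree $k-r$.

Since $m$ is proportional to $k$, the monomials of degree at most $k-r$ outnumber those of degree less than $k-2r$ by a factor exponential in $k$. We can therefore choose $w$ much larger than the second number and much smaller than the first. The price of H\"older's inequality is then negligible. At the same time the system is so overdetermined that each translation loses about $\kappa k$ degrees of freedom, and this yields the saving $H^{\kappa k}$. A form $G$ of low degree merely adds a few more monomials to be removed, which explains why no factor $2^d$ arises in the number of blocks.

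Averaging over translations and then taking a high moment is Vinogradov's idea; see \cite{PPW} for a version in several variables. Our mean value estimate adapts a device that Ben-Eliezer, Hod and Lovett \cite{BHL} used to study the bias of random polynomials over $\mathbb F_2$. We also dilate the translations. Diao and Wurzinger \cite{DW} do this to simplify the denominator of $\alpha$, while we do it to keep the frequency away from simple rationals.

\textbf{Plan of the paper.}
Section \ref{S2} contains the mean value estimate and three auxiliary lemmata. In Section \ref{S3} we combine these to bound exponential sums over several coupled blocks, and we deduce Theorems \ref{T1.3} and \ref{T1.4}. Section \ref{S4} converts such bounds into asymptotic formul\ae{}, and Section \ref{S5} completes the proofs of the remaining theorems.

\textbf{Notation.}
We write $e(z)=e^{2\pi iz}$, denote the maximum norm by $|\bx|$, and let $\|\alpha\|$ be the distance from $\alpha$ to $\Z$. Sums over vectors run over integer points. For a multi-index $\bj$ we put $\deg\bj=j_1+\dots+j_m$ and $\bt^\bj=t_1^{j_1}\cdots t_m^{j_m}$. An estimate involving $\eps$ is claimed for each $\eps>0$. Implied constants may depend on $\eps$, on $\lambda$, on the degrees and on the integral forms under discussion. They never depend on $X$, $H$, $Q$, $p$ or the real coefficients in a phase. Finally, $\frM_j(Q)$ is the set of $\alpha\in\R$ such that $\|q\alpha\|\le QX^{-j}$ for some natural number $q\le Q$, and $\frm_j(Q)=\R\setminus\frM_j(Q)$.

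\section{Mean values and auxiliary estimates}\label{S2}

From now on we fix $\lambda\in(0,1/10]$ and suppose that $k$ is large in terms of $\lambda$. Recalling \eqref{1.4}, we put
\[
r=\lceil\lambda k\rceil,\qquad l=k-r,\qquad v=\lfloor 5\kappa k/4\rfloor,\qquad m=r+2v,\qquad w=\Bigl\lfloor\frac12\binom{k-1}{r}\Bigr\rfloor .
\]
Thus $2v\le r$, $\lambda k\le m\le1.1\lambda k$ and $v-1\ge6\kappa k/5$. We also set
\[
M=\binom{m+k-2r-1}{m}\qquad\text{and}\qquad D=\binom{m+l}{m}.
\]
These count the monomials in $m$ variables of degree less than $k-2r$ and of degree at most $l$, respectively.

\begin{lemma}\label{L2.1}
One has
\[
kM\le w,\qquad k2^{\lambda k}\le w,\qquad 2w\le D\qquad\text{and}\qquad 4^rkD^2\le\lambda^{-4\lambda k}.
\]
\end{lemma}

\begin{proof}
Since $2v\log(1/\lambda)\le\lambda^2k/2$, we have
\[
M=\binom{k-r-1}{r}\prod_{i=1}^{2v}\frac{k-r-1+i}{r+i}\le\binom{k-r-1}{r}\lambda^{-2v}\le\binom{k-r-1}{r}e^{\lambda^2k/2}.
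\]
Moreover,
\[
\binom{k-r-1}{r}\binom{k-1}{r}^{-1}=\prod_{i=1}^{r}\Bigl(1-\frac r{k-i}\Bigr)\le e^{-r^2/k}\le e^{-\lambda^2k}.
\]
Hence $M\le3we^{-\lambda^2k/2}$, which gives the first inequality. The second follows from $\binom{k-1}{r}\ge((k-1)/r)^r\ge9^{\lambda k}$. The third holds because $\binom{k-1}{r}$ counts the monomials of degree at most $l-1$ in $r$ variables.

Finally, we have $D\le(e(k+2v)/m)^m\le(3/\lambda)^m$ and $6\le\lambda^{-0.78}$. Therefore
\[
4^rD^2\le(6/\lambda)^{2m}\le\lambda^{-3.92\lambda k},
\]
and the last inequality follows.
\end{proof}

For $H\in\N$, let $\calT$ be the set of tuples $\ut=(\bt_1,\dots,\bt_{2w})$ with $\bt_h\in\{1,\dots,H\}^m$ for all $h$. We write
\[
\sigma_\bj(\ut)=\sum_{h=1}^w\bigl(\bt_h^\bj-\bt_{w+h}^\bj\bigr).
\]
The next lemma concerns a Parsell--Vinogradov system far below its critical exponent. Over $\Z$ the sharp order of growth is known by work of Guo and Zhang \cite{GZ}. An elementary argument suffices here, and it also works modulo primes.

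\begin{lemma}\label{L2.2}
The number of $\ut\in\calT$ with $\sigma_\bj(\ut)=0$ whenever $\deg\bj\le l$ is $O(H^{2w(m-v)})$. The same bound holds if the equations are replaced by congruences modulo a prime $p\ge H$.
\end{lemma}

\begin{proof}
We work over an algebraic closure $\Omega$ of $\Q$ or of $\mathbb F_p$, as appropriate. The numbers $1,\dots,H$ are distinct in $\Omega$. Write $\bt_h=(\by_h,\bz_h)$, where $\by_h$ has $v$ coordinates and $\bz_h$ has $r+v$ coordinates. Let $V(\bz)$ be the vector of all monomials in $\bz$ of degree at most $l-1$. Call an index $h$ \emph{dependent} if $V(\bz_h)$ lies in the span of $V(\bz_1),\dots,V(\bz_{h-1})$.

Fix $\bz_1,\dots,\bz_{h-1}$, and let $Z$ be the set of $\bz\in\Omega^{r+v}$ for which $V(\bz)$ lies in that span. It is defined by polynomials of degree less than $l$. Suppose that $\dim Z\ge r$. Then some $r$ coordinates are algebraically independent on a component of $Z$, so the vectors $V(\bz)$ with $\bz\in Z$ span a space of dimension at least
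\[
\binom{l-1+r}{r}=\binom{k-1}{r}\ge2w.
\]
This is impossible, as $h-1<2w$. Thus $\dim Z<r$. By B\'ezout's theorem the sum of the degrees of the components of $Z$ is bounded in terms of $k$, so the usual slicing argument shows that $Z$ contains $O(H^r)$ points of $\{1,\dots,H\}^{r+v}$. It follows that the number of tuples $(\bz_1,\dots,\bz_{2w})$ with exactly $b$ dependent indices is
\[
O(H^{2w(r+v)-bv}).
\]

For such a tuple, the vectors $V(\bz_1),\dots,V(\bz_{2w})$ have rank $2w-b$. Our system includes the equations
\[
\sum_{h=1}^w\bigl(y_{h,i}V(\bz_h)-y_{w+h,i}V(\bz_{w+h})\bigr)=\mathbf 0\qquad(1\le i\le v).
\]
For each $i$ these admit at most $H^b$ choices of $(y_{1,i},\dots,y_{2w,i})$. Each value of $b$ therefore contributes $O(H^{2w(r+v)})$ solutions, and $r+v=m-v$.
\end{proof}

We shall use Birch's estimate in the following form.

\begin{lemma}\label{L2.3}
Let $J\ge2$ and $j\ge2$, and let $\Phi_1,\dots,\Phi_J$ be integral forms of degree $j$ in $n$ variables. Suppose that $\Lambda>0$ satisfies $B(\boldsymbol\Phi)>2^{j-1}J(j-1)\Lambda$. Let $\gamma_1,\dots,\gamma_J\in\R$, let $g$ be a real polynomial of degree less than $j$, and let $\calB$ be a product of $n$ intervals of length at most $2X$. If $1\le R\le X^j$, then either
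\[
\sum_{\bx\in\calB}e\bigl(\gamma_1\Phi_1(\bx)+\dots+\gamma_J\Phi_J(\bx)+g(\bx)\bigr)\ll X^{n+\eps}R^{-\Lambda},
\]
or there is a natural number $q\le R$ with $\|q\gamma_i\|\le RX^{-j}$ for $1\le i\le J$.
\end{lemma}

\begin{proof}
Combine Lemmata 2.5 and 3.3 of \cite{Bir}, taking $R=X^{J(j-1)\theta}$ with $\theta\le1$. The estimate is uniform in $g$, which is eliminated by the differencing in Lemma 2.1 of that paper. It is also uniform in the position of $\calB$, since an integral translation changes only $g$.
\end{proof}

The forms to which this will be applied are Taylor coefficients. For a form $\psi$ of degree $k$ in $n$ variables and an $n\times m$ matrix $W$, define $\psi_\bj$ by
\begin{equation}\label{2.1}
\psi(\bx+W\bt)=\sum_{\bj}\bt^\bj\psi_\bj(\bx;W).
\end{equation}
Then $\psi_\bj$ is homogeneous of degree $k-\deg\bj$ in $\bx$ and of degree $\deg\bj$ in $W$. The next lemma is proved by specialising to a diagonal, as in \cite[Lemma 3.3]{Bir} and in Brandes' work on linear spaces \cite{Bra}.

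\begin{lemma}\label{L2.4}
There is an integral matrix $W$ such that, for each $j$ with $1\le j\le l$, the system of forms $\psi_\bj(\bx;W)$ with $\deg\bj=j$ has Birch rank at least $B(\psi)-D$.
\end{lemma}

\begin{proof}
Fix $j$, and let $J\le D$ be the number of multi-indices of degree $j$. For non-zero $\bh\in\C^J$ put
\[
Z_\bh=\Bigl\{(\bx,W)\in\C^{n+nm}:\sum_{\deg\bj=j}h_\bj\nabla_\bx\psi_\bj(\bx;W)=\mathbf 0\Bigr\}.
\]
Choose $\bc\in\C^m$ with $\sum_\bj h_\bj\binom{j}{\bj}\bc^\bj\ne0$, where $\binom{j}{\bj}$ is the multinomial coefficient. Let $L$ be the $n$-dimensional linear space of pairs $(\bx,\bx\bc^T)$. On $L$ we have
\[
(\nabla\psi)(\bx+W\bt)=(1+\bc\cdot\bt)^{k-1}\nabla\psi(\bx).
\]
Comparing coefficients gives
\[
\nabla_\bx\psi_\bj(\bx;W)=\binom{k-1}{j}\binom{j}{\bj}\bc^\bj\,\nabla\psi(\bx)
\]
on $L$. Hence $Z_\bh\cap L$ is isomorphic to $\calV^*(\psi)$. As $Z_\bh$ is a cone, each of its components meets $L$ at the origin. The affine dimension theorem therefore yields $\dim Z_\bh\le nm+\dim\calV^*(\psi)$.

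The union of the sets $Z_\bh$ over $\bh\in\mathbb P^{J-1}$ is an algebraic set of dimension at most $nm+\dim\calV^*(\psi)+J-1$. Its fibre above $W$ is the locus $\calV^*$ of the system in the lemma. For $W$ in a non-empty Zariski open set, this fibre has dimension less than $\dim\calV^*(\psi)+D$. We intersect these open sets over $j$ and choose an integral point.
\end{proof}

The forms $\psi_\bj$ with $\deg\bj=l$ have degree only $r$, so they detect the Diophantine nature of a frequency only down to the scale $X^{-r}$. A dilation brings the relevant part of $\alpha$ into this range.

\begin{lemma}\label{L2.5}
Suppose that $H\ge2$, $H^{10k}\le X^r$ and $\alpha\in\frm_k(H^{8k})$. Then there is a natural number $a\le X/H$ with $a^l\alpha\in\frm_r(H^{3k})$.
\end{lemma}

\begin{proof}
Suppose not. Put $P=H^{3k}$, and let $I\ge0$ be the largest integer with $2^I\le X/H$. For $0\le i\le I$ there is then a fraction $b_i/q_i$ with $q_i\le P$ and
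\[
|2^{il}\alpha-b_i/q_i|\le PX^{-r}.
\]
For $i<I$ it follows that
\[
\Bigl|\frac{2^lb_i}{q_i}-\frac{b_{i+1}}{q_{i+1}}\Bigr|\le(2^l+1)PX^{-r}<H^kPX^{-r}\le P^{-2},
\]
so the two fractions coincide. Thus $b_I/q_I=2^{Il}b_0/q_0$, and
\[
|q_0\alpha-b_0|\le P^2X^{-r}2^{-Il}\le P^2X^{-r}(2H/X)^l\le H^{8k}X^{-k}.
\]
This contradicts the hypothesis on $\alpha$.
\end{proof}

\section{Weyl estimates for general forms}\label{S3}

Let $u\ge1$ and $0\le d<k$ be integers with $\binom{uk+d}{d}\le2^{\lambda k}$. For $1\le i\le u$, let $\psi_i$ be an integral form of degree $k$ in $n_i$ variables $\bx_i$, and assume that $B(\psi_i)\ge\lambda^{-4\lambda k}$. Write $n=n_1+\dots+n_u$ and $\bx=(\bx_1,\dots,\bx_u)$. We consider phases
\[
\phi(\bx)=\phi_1(\bx_1)+\dots+\phi_u(\bx_u)+\chi(\bx),\qquad \phi_i=\alpha\psi_i+g_i,
\]
where $g_i$ and $\chi$ are real polynomials with $\deg g_i<k$ and $\deg\chi\le d$. Put
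\[
f(\alpha)=\sum_{|\bx|\le X}e(\phi(\bx)).
\]
The main result of this section says that the savings from the $u$ blocks multiply, in spite of the coupling term $\chi$.

\begin{proposition}\label{P3.1}
If $1\le Q\le X^{k/2}$ and $\alpha\in\frm_k(Q)$, then
\[
f(\alpha)\ll X^{n+\eps}Q^{-u\delta},
\]
uniformly in $g_1,\dots,g_u$ and $\chi$.
\end{proposition}

For each $i$ we fix a matrix $W_i$ as in Lemma~\ref{L2.4}, and write $\psi_{i,\bj}$ for the coefficients in \eqref{2.1}. When $k-2r\le j\le l$, the forms $\psi_{i,\bj}$ with $\deg\bj=j$ have degree $k-j\in[r,2r]$, and their number lies between $2$ and $D$. By Lemma~\ref{L2.1} their Birch rank is at least
\[
4^rkD^2-D>2^{2r-1}D\cdot2r\cdot4w.
\]
Thus Lemma~\ref{L2.3} applies to each of these systems with
\begin{equation}\label{3.1}
\Lambda=4w,\qquad 1\le R\le X^r.
\end{equation}

Let $a$ and $H$ be natural numbers with $aH\le X$. We expand
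\[
\phi_i(\bx_i+aW_i\bt)=\sum_\bj\bt^\bj\phi_{i,\bj}(\bx_i),
\]
and observe that
\begin{equation}\label{3.2}
\phi_{i,\bj}=\alpha a^{\deg\bj}\psi_{i,\bj}+(\text{terms of degree less than }k-\deg\bj).
\end{equation}
For $\ut\in\calT$, let $\calB_i(\ut)$ be the set of $\bx_i$ with $|\bx_i+aW_i\bt_h|\le X$ for $1\le h\le2w$. It is a product of intervals of length at most $2X$. Define
\[
U_i(\ut)=X^{-n_i}\Biggl|\sum_{\bx_i\in\calB_i(\ut)}e\Bigl(\sum_\bj\sigma_\bj(\ut)\phi_{i,\bj}(\bx_i)\Bigr)\Biggr|,
\]
so that $U_i(\ut)\ll1$. Let $\calT_0$ be the set of $\ut\in\calT$ with $\sigma_\bj(\ut)=0$ whenever $\deg\bj<k-2r$, and put
\[
\Theta_i=H^{-2wm}\sum_{\ut\in\calT_0}U_i(\ut).
\]

\begin{lemma}\label{L3.2}
One has $|X^{-n}f(\alpha)|^{2w}\ll H^{2uw}\Theta_1\cdots\Theta_u$.
\end{lemma}

\begin{proof}
Let $A(\bx)=e(\phi(\bx))$ for $|\bx|\le X$, and let $A(\bx)=0$ otherwise. Let $W$ be the block diagonal matrix formed from $W_1,\dots,W_u$. In this proof $\by$ denotes an element of $\{1,\dots,H\}^{um}$. We have
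\[
f(\alpha)=H^{-um}\sum_{\bx\in\Z^n}\sum_\by A(\bx+aW\by).
\]
Since $aH\le X$, only $O(X^n)$ points $\bx$ contribute. H\"older's inequality gives
\begin{equation}\label{3.3}
|X^{-n}f(\alpha)|^{2w}\ll X^{-n}H^{-2wum}\sum_\bx\Biggl|\sum_{\by_1,\dots,\by_w}\prod_{h=1}^wA(\bx+aW\by_h)\Biggr|^2.
\end{equation}

The coordinates of $\by$ fall into $u$ groups of size $m$. Let $\mathcal M$ consist of the monomials of degree less than $k-2r$ that involve only one group, together with all monomials in $\by$ of degree at most $d$. By Lemma~\ref{L2.1},
\[
k\,\#\mathcal M\le ukM+k\binom{um+d}{d}\le2uw.
\]
We classify the tuples $(\by_1,\dots,\by_w)$ according to the values of the sums $\mu(\by_1)+\dots+\mu(\by_w)$ with $\mu\in\mathcal M$. Each sum takes at most $wH^k$ values, so there are $O(H^{2uw})$ classes. We apply Cauchy's inequality to the sum over classes in \eqref{3.3}, expand the squares and move the sum over $\bx$ inside. This yields
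\begin{equation}\label{3.4}
|X^{-n}f(\alpha)|^{2w}\ll\frac{H^{2uw}}{X^nH^{2wum}}\sum_{\by_1,\dots,\by_{2w}}\Biggl|\sum_\bx\prod_{h=1}^wA(\bx+aW\by_h)\overline{A(\bx+aW\by_{w+h})}\Biggr|,
\end{equation}
where the outer sum is restricted by the conditions
\begin{equation}\label{3.5}
\sum_{h=1}^w\bigl(\mu(\by_h)-\mu(\by_{w+h})\bigr)=0\qquad(\mu\in\mathcal M).
\end{equation}

For each $\bx$, the polynomial $\chi(\bx+aW\by)$ has degree at most $d$ in $\by$. By \eqref{3.5} it cancels from the phase in \eqref{3.4}. The inner sum then factorises, and its modulus is $X^nU_1(\ut^{(1)})\cdots U_u(\ut^{(u)})$, where $\ut^{(i)}$ is formed from the $i$-th groups of $\by_1,\dots,\by_{2w}$. Furthermore, \eqref{3.5} implies that every $\ut^{(i)}$ lies in $\calT_0$. All terms are non-negative, so we may extend the outer sum to $\calT_0^u$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3.1}]
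Take $H=\lfloor Q^{\lambda/(5k)}\rfloor$. If $H<w$, then $Q\ll1$ and there is nothing to prove. We may thus assume that $H\ge w$. We have
\[
H^{8k}\le Q\qquad\text{and}\qquad H^{10k}\le Q^{2\lambda}\le X^r.
\]
By Lemma~\ref{L2.5} we can choose $a\le X/H$ with
\begin{equation}\label{3.6}
a^l\alpha\in\frm_r(H^{3k}).
\end{equation}
We claim that
\begin{equation}\label{3.7}
\Theta_i\ll X^\eps H^{-2wv}\qquad(1\le i\le u).
\end{equation}

By Lemma~\ref{L2.2}, the tuples $\ut$ with $\sigma_\bj(\ut)=0$ for all $\bj$ of degree at most $l$ contribute $O(H^{-2wv})$ to $\Theta_i$. For any other $\ut\in\calT_0$, let $j$ be the least degree of a multi-index $\bj$ with $\sigma_\bj(\ut)\ne0$. Then $k-2r\le j\le l$. By \eqref{3.2}, the phase in $U_i(\ut)$ is
\[
\sum_{\deg\bj=j}\alpha a^j\sigma_\bj(\ut)\,\psi_{i,\bj}(\bx_i)+(\text{terms of degree less than }k-j).
\]
We apply Lemma~\ref{L2.3} with $R=H^k$ and $\Lambda=4w$, as permitted by \eqref{3.1}.

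Suppose that its second alternative holds, with denominator $q\le H^k$. Choose $\bj$ of degree $j$ with $\sigma_\bj(\ut)\ne0$, and put $q'=q|\sigma_\bj(\ut)|$. Then $1\le q'\le wH^{2k}\le H^{3k}$. Since $a\le X$, we also have
\[
\|q'a^l\alpha\|\le a^{l-j}\|q'a^j\alpha\|\le X^{l-j}H^kX^{j-k}=H^kX^{-r}.
\]
This contradicts \eqref{3.6}. The first alternative must therefore hold, and it gives
\[
U_i(\ut)\ll X^\eps H^{-4wk}\le X^\eps H^{-2wv}.
\]
As $\#\calT=H^{2wm}$, this proves \eqref{3.7}.

Lemma~\ref{L3.2} now shows that
\[
f(\alpha)\ll X^{n+\eps}H^{-u(v-1)}.
\]
Since $v-1\ge\kappa k$, we have $H^{v-1}\gg Q^{\lambda\kappa/5}=Q^\delta$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.3}]
Put $Q=\frac13\min\{q,X^k/q\}$, so that $Q\le X^{k/2}$. We may assume that $Q\ge1$. If $q'\le Q$ and $\|q'\alpha\|\le QX^{-k}$, then
\[
\|q'b/q\|\le QX^{-k}+Qq^{-2}<1/q.
\]
This forces $q\mid q'$, which is impossible. Thus $\alpha\in\frm_k(Q)$, and the theorem is the case $u=1$, $d=0$ of Proposition~\ref{P3.1}.
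\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.4}]
We use the notation of this section with $u=1$, $d=0$, $\psi_1=F$ and $g_1=\chi=0$. Let $\alpha=b/p$ with $p\nmid b$, and take $a=1$ and $H=\lfloor p^{1/(\kappa k)}\rfloor$. Then
\[
H\le X\le p,\qquad H^v\le p^{5/4}\qquad\text{and}\qquad X^r\ge p^{\lambda/\kappa}\ge p^2.
\]
By the second part of Lemma~\ref{L2.2}, the tuples with $p\mid\sigma_\bj(\ut)$ for all $\bj$ of degree at most $l$ contribute $O(H^{-2wv})$ to $\Theta_1$.

For any other $\ut\in\calT_0$, let $j$ be the least degree of a multi-index $\bj$ with $p\nmid\sigma_\bj(\ut)$. Again $k-2r\le j\le l$. Multi-indices of smaller degree contribute integers to the phase of $U_1(\ut)$, and may be omitted. We apply Lemma~\ref{L2.3} with $R=p/2$ and $\Lambda=4w$. If $q\le R$ and $p\nmid\sigma_\bj(\ut)$, then
\[
\|qb\sigma_\bj(\ut)/p\|\ge1/p>RX^{-r}\ge RX^{j-k},
\]
so the second alternative fails. Hence $U_1(\ut)\ll X^\eps p^{-4w}\le X^\eps H^{-2wv}$.

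Thus \eqref{3.7} holds once more. Since $v-1\ge6\kappa k/5$ and $X\le p$, Lemma~\ref{L3.2} gives
\[
f(b/p)\ll X^{s+\eps}H^{-(v-1)}\ll X^sp^{-7/6}
\]
when $\eps$ is small. The theorem follows by orthogonality of the additive characters modulo $p$.
\end{proof}

\section{The circle method framework: Minor and major arcs}\label{S4}

In this section $F$ is any integral form of degree $k$ in $s$ variables, and $G_1,\dots,G_\rho$ are integral forms of degree $d$, where $\rho\ge0$ and $2\le d<k$. Write
\[
T(\alpha,\bbet)=\sum_{|\bx|\le X}e\bigl(\alpha F(\bx)+\beta_1G_1(\bx)+\dots+\beta_\rho G_\rho(\bx)\bigr),
\]
and put $\tau=2(\rho d+2)$.

\begin{proposition}\label{P4.1}
Suppose that, uniformly in $\bbet$ and in $1\le Q\le X^{k/2}$, one has
\begin{equation}\label{4.1}
\sup_{\alpha\in\frm_k(Q)}|T(\alpha,\bbet)|\ll X^{s+\eps}Q^{-\tau}.
\end{equation}
If $\rho\ge1$, assume also \eqref{1.3}. Then the system $F=G_1=\dots=G_\rho=0$ satisfies the asymptotic formula. The constant $\calC$ is positive if there are non-singular zeros over $\R$ and over every $\Q_p$.
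\end{proposition}

\begin{proof}
Dirichlet's theorem shows that $\frM_k(X^{k/2})=\R$. Moreover, the set $\frM_k(Q)\cap[0,1)$ has measure at most $2Q^2X^{-k}$. A dyadic dissection therefore leads from \eqref{4.1} to the bound
\begin{equation}\label{4.2}
\int_{\frm_k(X^\theta)\cap[0,1)}|T(\alpha,\bbet)|\dd\alpha\ll X^{s-k-(\tau-2)\theta+\eps}\qquad(0<\theta\le1).
\end{equation}

Suppose first that $\rho\ge1$. We appeal to Proposition 3.1 of Brandes and Parsell \cite{BP}, which places no restriction on the shape of $F$. With their parameters chosen as $t=\tau$, $t_0=\sigma=1$ and $\Delta=0$, it reads as follows. Assume that \eqref{4.1} with $Q=X^\theta$ and \eqref{4.2} hold for all $\theta\in(0,1]$. Assume also that $\tau>\rho d+2$ and
\[
\frac{2^{d-1}\rho d}{B(\bG)}+\frac{\rho d+2}{\tau}<1,\qquad
\frac{2^{d-1}\rho(\rho+1)(d-1)}{B(\bG)}+\frac{\rho+2}{\tau}<1.
\]
Then the asymptotic formula holds, with the stated criterion for positivity. In each of the two inequalities the second fraction is at most $1/2$. The first is less than $1/2$ by \eqref{1.3}, since $(\rho+1)(d-1)\ge d$. This settles the case $\rho\ge1$.

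Now let $\rho=0$, so that $\tau=4$. Put
\[
S(q,b)=q^{-s}\sum_{\bx\bmod q}e(bF(\bx)/q)\qquad\text{and}\qquad I(\gamma)=\int_{[-1,1]^s}e(\gamma F(\bx))\dd\bx .
\]
For $q\le X$, dividing $\bx$ into residue classes gives the standard approximation
\begin{equation}\label{4.3}
T(b/q+\gamma X^{-k})=X^sS(q,b)I(\gamma)+O\bigl(X^{s-1}q(1+|\gamma|)\bigr).
\end{equation}
If $q\ge2$, $(b,q)=1$ and $X=q^5$, then $b/q\in\frm_k(q/2)$. If $|\gamma|\ge2$ and $X=|\gamma|^5$, then $\gamma X^{-k}\in\frm_k(|\gamma|/2)$. Comparing \eqref{4.1} with \eqref{4.3} in these two situations, we obtain
\begin{equation}\label{4.4}
S(q,b)\ll q^{\eps-4}\qquad\text{and}\qquad I(\gamma)\ll(1+|\gamma|)^{\eps-4}.
\end{equation}
Hence the singular series and the singular integral,
\[
\mathfrak S=\sum_{q=1}^\infty\sum_{\substack{b\bmod q\\(b,q)=1}}S(q,b)\qquad\text{and}\qquad\mathfrak J=\int_\R I(\gamma)\dd\gamma,
\]
converge absolutely.

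Return to a general large $X$, and put $Y=X^{1/10}$. The arcs $|\alpha-b/q|\le YX^{-k}$ with $q\le Y$ and $(b,q)=1$ are disjoint in $\R/\Z$. They cover $\frM_k(Y)$ and have total measure $O(Y^3X^{-k})$. We integrate \eqref{4.3} over them, complete the sum and the integral by means of \eqref{4.4}, and use \eqref{4.2} on the complement. The outcome is
\[
N_F(X)=X^{s-k}\bigl(\mathfrak S\mathfrak J+O(Y^5X^{-1}+X^\eps Y^{-2})\bigr).
\]
Given absolute convergence, the interpretation of $\mathfrak S\mathfrak J$ as a product of local densities and the criterion for its positivity are classical; see \cite[Sections 6 and 7]{Bir}.
\end{proof}

\section{The endgame}\label{S5}

We first prove Theorem~\ref{T1.5}. Fix $\bx_0$ and $\bbet$, and regard the phase of $T(\alpha,\bbet)$ as a polynomial in $\bx_1,\dots,\bx_u$. It has the shape considered in Section \ref{S3}, with
\[
\psi_i(\bx_i)=F_i(\mathbf 0,\bx_i),\qquad g_i(\bx_i)=\alpha\bigl(F_i(\bx_0,\bx_i)-F_i(\mathbf 0,\bx_i)\bigr)
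\]
and
\[
\chi=\alpha E+\beta_1G_1+\dots+\beta_\rho G_\rho .
\]
The forms $\psi_i$ do not depend on $\bx_0$ or $\bbet$, and Proposition~\ref{P3.1} is uniform in $g_i$ and $\chi$. Summing trivially over $\bx_0$, we find that
\[
T(\alpha,\bbet)\ll X^{s+\eps}Q^{-u\delta}
\]
whenever $1\le Q\le X^{k/2}$ and $\alpha\in\frm_k(Q)$. By \eqref{1.5} we have $u\delta\ge\tau$. Thus \eqref{4.1} holds, and Theorem~\ref{T1.5} follows from Proposition~\ref{P4.1}.

It remains to deduce Theorems \ref{T1.1} and \ref{T1.2}. For the former we take $\rho=0$ and $d=2$. Given $\eta$, fix $\lambda\in(0,1/10]$ with $\lambda^{-4\lambda}<1+\eta$, and set
\[
u_0=10/\delta\qquad\text{and}\qquad u=\lceil2(\rho d+2)/\delta\rceil .
\]
Then $2u\le u_0\max\{1,\rho d\}$, so in either theorem each block has at most $s/(2u)$ variables.

We collect blocks into a group until it has at least $s/(2u)$ variables, and then begin a new group. Each group has fewer than $s/u$ variables, so we can form $u$ groups in this way. Call them $\bx_1,\dots,\bx_u$, and let $\bx_0$ consist of the remaining variables. Then
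\[
F(\bx)=\psi_1(\bx_1)+\dots+\psi_u(\bx_u)+E(\bx_0).
\]
A non-zero singular point of some $\psi_i$, extended by zeros, would be a singular point of $F$. Hence each $\psi_i$ is non-singular. Since $u$ does not depend on $k$, for large $k$ we have
\[
B(\psi_i)\ge\frac{(1+\eta)^k}{2u}\ge\lambda^{-4\lambda k}\qquad\text{and}\qquad\binom{uk+d}{d}\le2^{\lambda k}.
\]
All hypotheses of Theorem~\ref{T1.5} are now met, and both theorems follow.

\begin{thebibliography}{99}

\bibitem{BHL} I. Ben-Eliezer, R. Hod and S. Lovett, \emph{Random low-degree polynomials are hard to approximate}, Comput. Complexity \textbf{21} (2012), 63--81.

\bibitem{Bir} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem{BDL} B. J. Birch, H. Davenport and D. J. Lewis, \emph{The addition of norm forms}, Mathematika \textbf{9} (1962), 75--82.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

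\bibitem{Bra} J. Brandes, \emph{Forms representing forms and linear spaces on hypersurfaces}, Proc. Lond. Math. Soc. \textbf{108} (2014), 809--835.

\bibitem{BP} J. Brandes and S. T. Parsell, \emph{The Hasse principle for diagonal forms restricted to lower-degree hypersurfaces}, Algebra Number Theory \textbf{15} (2021); arXiv:2003.04350.

\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, \emph{Forms in many variables and differing degrees}, J. Eur. Math. Soc. \textbf{19} (2017), 357--394.

\bibitem{BPr} T. D. Browning and S. M. Prendiville, \emph{Improvements in Birch's theorem on forms in many variables}, J. Reine Angew. Math. \textbf{731} (2017), 203--234.

\bibitem{DW} Y. Diao and L. Wurzinger, \emph{Forms and polynomial covers in many variables}, arXiv:2611.33114.

\bibitem{GZ} S. Guo and R. Zhang, \emph{On integer solutions of Parsell--Vinogradov systems}, Invent. Math. \textbf{218} (2019), 1--81.

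\bibitem{HL} M. Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.

\bibitem{PPW} S. T. Parsell, S. M. Prendiville and T. D. Wooley, \emph{Near-optimal mean value estimates for multidimensional Weyl sums}, Geom. Funct. Anal. \textbf{23} (2013), 1962--2024.

\bibitem{TJ1} A. Theorin Johansson, \emph{The Hasse principle for diagonal forms restricted to a hypersurface of adjacent degree}, arXiv:2601.18581.

\bibitem{TJ2} A. Theorin Johansson, \emph{On the Hasse principle for a block-diagonal form and a form of lower degree}, arXiv:2610.35639.

\bibitem{W99} T. D. Wooley, \emph{On Weyl's inequality, Hua's lemma, and exponential sums over binary forms}, Duke Math. J. \textbf{100} (1999), 373--423.

\bibitem{W19} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. \textbf{118} (2019), 942--1016.

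\end{thebibliography}
\end{document}
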